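# Latent Dirichlet Allocation is learnable in polynomial time with no condition on the topics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efficient methods with guarantees for Latent Dirichlet Allocation (LDA) require structure in the topics, such as linear independence or anchor words. Methods that do without it use a number of documents exponential in the number $K$ of topics. We show that neither price has to be paid. For any fixed, known concentration parameter, arbitrary topics and their weights can be recovered to Wasserstein error $\epsilon$ from documents of $O(\epsilon^{-2}\log K)$ words, in time polynomial in $K$, the vocabulary size and $1/\epsilon$. The distribution of documents of any length can be learned in total variation in polynomial time. The document length is optimal for polynomial sample size, and the degree of the polynomial must grow linearly with the concentration, as ours does. Behind these results are two strengthenings of the correspondence between admixture and mixture of product models. We find its exact inverse Lipschitz constant, which is polynomial in the document length, and we show that the inversion can be carried out efficiently. The algorithm extends to Pitman–Yor admixtures. We also obtain a posterior contraction bound that is uniform over all topic configurations.

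**Keywords.** Latent Dirichlet Allocation, mixture models, inverse bounds, polynomial-time learning, Pitman–Yor process, contraction rate.

## 1. Introduction

Hierarchical models describe grouped data through a collection of latent subpopulations shared by the groups. In applications these subpopulations are the object of interest, and there are often hundreds of them. It is therefore not enough that they are identifiable. One needs to know whether they can be recovered from a feasible amount of data, with a feasible amount of computation, when their number is large.

We study this question for Latent Dirichlet Allocation [5, 22]. A corpus has $m$ documents of $N$ words from a vocabulary of size $V$, and each document mixes $K$ topics in Dirichlet proportions with concentration parameter $a=\overline\alpha$. In the simpler *mixture of product* model, each document has a single topic. Do, Chakraborty, Terhorst and Nguyen [12] established an algebraic correspondence between the two models. They deduced that arbitrary distinct topics are identifiable when $N\ge 2K-1$, and obtained contraction rates with unspecified constants that depend on the true topics. Polynomial-time algorithms, on the other hand, have been available only under assumptions on the topics (see Section 2.4).

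The main goal of this paper is to remove those assumptions. For *every* collection of $K$ topics and weights, we recover the mixing measure to Wasserstein error $\epsilon$ with
$$N=O\Big(\frac{\log K}{\epsilon^2}\Big)\ \text{words per document},\qquad (KV)^{O(1)}\Big(\frac{\log (2K)}{\epsilon}\Big)^{O(1+a)}\ \text{documents and operations},$$
up to a factor depending on $a$. The topics may be linearly dependent, arbitrarily close to one another, or far more numerous than the words.

Two obstacles are specific to admixtures. In a mixture of products, the matrix of joint probabilities of two strings of $n$ words has rank at most $K$, which spectral methods exploit. In LDA its rank can be $\binom{K+n-1}{n}$. The correspondence of [12] restores rank $K$, but its coefficients are exponentially large in $N$, so it cannot be applied directly to sampled documents.

Our contributions are as follows. First, we show that the correspondence is far more stable than its coefficients suggest: its best inverse Lipschitz constant has a closed form and is of order $N^{2a}$ (Theorem 1). Second, we make the inversion algorithmic (Theorem 2). A rough model of single-topic documents of length $n$ lets us extract, from LDA data, very accurate statistics of single-topic documents of length $2n+1$. The first result gives inverse bounds and posterior contraction rates that are uniform in the topics (Theorem 3 and Corollary 1). The second gives our main result, the polynomial-time learning algorithm (Theorem 4), which also covers Pitman–Yor admixtures. Finally, we prove lower bounds for the document length and for the dependence on $a$ (Theorem 5).

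The results have limitations. The degree of the polynomial is large, and the algorithm is not proposed for practical use. The concentration parameter is assumed known, as in [1, 12]. For short documents this assumption cannot be dropped (Remark 4).

The paper is organized as follows. Section 2 develops the two strengthenings of the correspondence. Section 3 treats inverse bounds and posterior contraction. Section 4 contains the learning theorem and the lower bounds, and Section 5 discusses open problems. Theorem 2 is proved in Section 6, and the remaining proofs are in the appendix.

### 1.1. Notations

Write $[V]=\{1,\dots,V\}$, $x^{[n]}=x(x+1)\cdots(x+n-1)$, and $\Delta^{V-1}$ for the set of distributions on $[V]$. For a signed measure $P$ on a finite set, $\|P\|$ is its $\ell_1$ norm and $Pf=\sum_xP(x)f(x)$. Thus $d_{TV}(P,Q)=\frac12\|P-Q\|$. The Euclidean norm is $|\cdot|$.

The set of probability measures on $\Delta^{V-1}$ with at most $K$ atoms is $\mathcal O_K$. The Wasserstein distance $W_1$ is taken with ground metric $d_{TV}$. Up to a factor 2, it dominates the Euclidean version used in [12].

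For a non-negative vector $p$, put $p^\circ=p/\|p\|$, and let $p^\circ$ be uniform if $p=0$. Since $\big\|p-\|p\|p'^\circ\big\|\le\|p-p'\|+\big|\|p\|-\|p'\|\big|$, we have
$$\|p\|\,d_{TV}(p^\circ,p'^\circ)\le\|p-p'\|. \tag{1}$$

Constants $C$ and those in $O(\cdot)$ are absolute. Running time counts arithmetic operations on real numbers and draws of random numbers. Symmetric eigenvalue problems and linear programs of polynomial size are counted as polynomial-time steps.

## 2. Quantitative correspondence between LDA and mixture models

### 2.1. Hierarchical models and their generating functions

Let $G=\sum_kw_k\delta_{\theta_k}\in\mathcal O_K$. The mixture of product model for $n$ words is
$$A_n=p^{\mathscr M}_{G,n}=\sum_kw_k\theta_k^{\otimes n}.$$
In LDA one draws $q\sim\mathrm{Dir}(aw_1,\dots,aw_K)$ and then i.i.d. words from $\sum_kq_k\theta_k$.

By [12, Theorem 1], LDA is the case $\sigma=0$ of the following construction, where $a>0$ and $0\le\sigma<1$. Draw a random partition of $[n]$, giving a partition with block sizes $n_1,\dots,n_r$ the probability
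$$\frac{\prod_{i=1}^{r-1}(a+i\sigma)}{(a+1)^{[n-1]}}\prod_{i=1}^r(1-\sigma)^{[n_i-1]}. \tag{2}$$
Then fill the blocks independently with documents from $A_{n_1},\dots,A_{n_r}$. Denote the resulting law by $B_n=p^{\mathscr L}_{G,n}$. For $\sigma>0$ we call it the *Pitman–Yor admixture*.

The partitions (2) are exchangeable, are consistent in $n$, and can be drawn in polynomial time by the Chinese restaurant process [21]. In particular, any $j$ words of a document from $B_n$ have law $B_j$. Formula (2) also makes sense when $a$ is replaced by $0$, and we write $B_n^*$ for the corresponding law. If $\sigma=0$, then $B_n^*=A_n$.

To a signed measure $P$ on $[V]^n$ attach the polynomial $\sum_xP(x)t_{x_1}\cdots t_{x_n}$ in $t_1,\dots,t_V$, denoted by the same letter. The $\ell_1$ norm of its coefficients is at most $\|P\|$, with equality if $P$ is exchangeable. This norm is submultiplicative, and multiplying polynomials corresponds to concatenating independent documents. For a formal power series $f$, let $[f]_n$ be its homogeneous part of degree $n$. Put
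$$s_n=\frac{(1-\sigma)^{[n-1]}}{n!},\qquad c_n=\frac{a^{[n]}}{n!},$$
$$S=\sum_{n\ge1}s_nA_n,\qquad L=\sum_{n\ge1}\frac{B_n^*}{n},\qquad F=1+\sum_{n\ge1}c_nB_n .$$
The next lemma is a form of the classical Markov–Krein identity; see [10, 21].

**Lemma 1.** *Whatever distributions $A_n$ are used to fill the blocks,*
$$L=\sum_{r\ge1}\frac{\sigma^{r-1}S^r}{r},\qquad F=\exp(aL).$$
*In particular, $1-\sigma S=\exp(-\sigma L)$, and $L=S$ when $\sigma=0$.*

*Proof.* Sum $\frac1{n!}\prod_i(1-\sigma)^{[n_i-1]}A_{n_i}$ over all $n$ and all partitions of $[n]$ into $r$ blocks. By the exponential formula, the result is $S^r/r!$. Inserting (2) gives the formula for $L$, and also $F=1+\sum_{r\ge1}a(a+\sigma)\cdots(a+(r-1)\sigma)S^r/r!$. This series equals $(1-\sigma S)^{-a/\sigma}$ if $\sigma>0$, and $e^{aS}$ if $\sigma=0$. ∎

### 2.2. The exact constant in the correspondence

Primes will indicate quantities built from a second mixing measure $G'$, with the same $a$.

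**Theorem 1.** *Let $\sigma=0$. For all $V$, $N$ and all finitely supported $G,G'$,*
$$d_{TV}(A_N,A_N')\le C^*(N,a)\,d_{TV}(B_N,B_N'),\qquad C^*(N,a)=\frac{(2a)^{[N]}-a^{[N]}}{a\,(N-1)!}.$$
*For each $N$ and $a$, no smaller constant has this property.*

*Proof.* For a series $f$ and a scalar series $\phi(z)$, write $f\ll\phi$ if $\|[f]_n\|$ is at most the coefficient of $z^n$ in $\phi$ for all $n\le N$. This relation is preserved by sums, products and exponentials.

Let $\mathsf D$ be the derivation that multiplies $[f]_n$ by $n$, and put $A=\sum_{n\ge1}A_n$. Lemma 1 gives $\mathsf DF=aAF$. With $E=F-F'$, we get $\mathsf DE=a(A-A')F+aA'E$, and hence
$$a(A-A')=(\mathsf DE-aA'E)\exp(-aL). \tag{3}$$
Let $\epsilon=\|B_N-B_N'\|$. By marginalization, $\|B_n-B_n'\|\le\epsilon$ for $n\le N$, so
$$E\ll\epsilon\{(1-z)^{-a}-1\},\qquad \mathsf DE\ll\epsilon az(1-z)^{-a-1}.$$
Since $A_n$ and $A_n'$ are probability distributions, $A'\ll z/(1-z)$ and $-aL\ll-a\log(1-z)$. Therefore $\exp(-aL)\ll(1-z)^{-a}$. Substituting in (3),
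$$A-A'\ll\epsilon z\big\{2(1-z)^{-2a-1}-(1-z)^{-a-1}\big\}.$$
The coefficient of $z^N$ on the right is $\epsilon C^*(N,a)$. Sharpness is proved in Appendix A. ∎

**Remark 1.**

(i) We have $C^*(N,a)\le2\prod_{j<N}(1+2a/j)\le2(eN)^{2a}$, and $C^*(N,a)\sim2N^{2a}/\Gamma(2a+1)$ as $N\to\infty$. This settles the question about the size of this constant raised in [12].

(ii) Bounding the inversion formula of [12] term by term gives a constant that is exponential in $N$. For $a=1$ it is $N2^{N-1}$, whereas $C^*(N,1)=N^2$. (The constant displayed in [12] equals $2^N-1$ in this case. It omits the factor $n$ that arises in differencing a product of $n$ terms.) The gain comes from writing $1/F$ as $\exp(-aL)$ instead of expanding it in powers of $F-1$.

### 2.3. An algorithmic correspondence

Theorem 1 does not say how to compute the inverse, because (3) involves the unknown $L$. We will replace $L$ by an estimate built from shorter documents. From now on, $M$ is an integer with
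$$M\ge\max\Big\{200,\ K,\ V,\ 1+\frac1a,\ \frac1{1-\sigma},\ (eN)^{2+2a}\Big\}. \tag{4}$$

**Theorem 2.** *Let $\kappa\ge1$ and $0\le n<\ell\le\min\{2n+1,N\}$ be integers. Suppose we have i.i.d. documents from $B_N$ and, if $n\ge1$, a sampler for a distribution $\widehat A_n$ with $\|\widehat A_n-A_n\|\le M^{-4}$. Then for any $f:[V]^\ell\to[-1,1]$, we can estimate $A_\ell f$ within $M^{-\kappa}$, with probability at least $1-M^{-2\kappa}$. The numbers of documents, calls to the sampler, evaluations of $f$ and other operations are $M^{O(\kappa)}$.*

The proof is given in Section 6.

**Remark 2.**

(i) The accuracy required of the input does not depend on the accuracy $M^{-\kappa}$ of the output. This is why errors do not accumulate when the theorem is iterated.

(ii) The proof does not use the finiteness of the support of $G$. It transfers any efficient method that learns a class of product mixtures from approximate expectations to the corresponding class of admixtures.

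### 2.4. Remarks on related work

Polynomial-time guarantees for topic models assume linear independence [1], anchor words [2], or catchwords and dominant topics [3]. Tensor methods handle more components than dimensions when the components are randomly perturbed [4].

Without assumptions on the topics, Rabani, Schulman and Swamy [23] learn single-topic mixtures from $2K-1$ words with a sample size exponential in $K$; see also Fan and Li [14]. Li, Rabani, Schulman and Swamy [17] treat general admixtures, again at a cost exponential in $K$. The exponential lower bound in [23] concerns the resolution of nearby topics from documents of length $O(K)$. It does not conflict with recovery at accuracy $\sqrt{\log K/N}$.

The statistical theory of LDA in [12, 19] treats $K$ and $V$ as fixed. Recently, Jiang [16] identified the concentration parameter from low-order moments under a rank condition. Nguyen and Ho [20] showed that $2K$ words are necessary and sufficient for identifiability when the concentration is unknown. Their rates, also for fixed $K$ and $V$, carry in general a factor $\Delta^{-(2K-4)}$, where $\Delta$ is the separation of the topics. To our knowledge, no earlier result recovers arbitrary LDA topics in time polynomial in $K$.

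Several ideas are borrowed. Taking the logarithm of a generating function is the basis of decompounding [7], and doubling the number of correct terms is Newton's method for power series [6]. The information bound in Lemma 2 is the argument behind correlation rounding [24]. The threshold $\sqrt{\log K}$ was found for Gaussian mixtures by Regev and Vijayaraghavan [25].

The subroutine in Appendix B adapts two techniques from the Gaussian mixture literature (see [13] for recent work there). One is the implicit moment method of Liu and Li [18] and of Diakonikolas and Kane [11]. The other is the refinement of warm starts across noise levels of Gatmiry, Kelner and Lee [15]. The subroutine also uses Shtarkov's normalized maximum likelihood [26] and Auerbach's lemma.

## 3. Inverse bounds and posterior contraction for short documents

When $N<2K-1$, the parameters are in general not identifiable. We show that they are nevertheless determined up to a small error.

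Draw a label $Z\sim w$ and then i.i.d. words $X_1,\dots,X_N$ from $\theta_Z$. Let $\bar\theta(x)=A_N(x,\cdot)^\circ$ be the law of the last word given that the first $N-1$ words are $x$. Define
$$r_N(G)=\mathbb E\,d_{TV}\big(\bar\theta(X_{<N}),\theta_Z\big).$$

**Lemma 2.** *For $G\in\mathcal O_K$, $r_N(G)\le\sqrt{\log K/(2N)}$. If the topics are at pairwise total variation distance at least $\Delta$, then also $r_N(G)\le Ke^{-(N-1)\Delta^2/2}$.*

*Proof.* The conditional mutual information $I(Z;X_i\mid X_{<i})=H(X_i\mid X_{<i})-H(X_1\mid Z)$ is non-increasing in $i$, by exchangeability. Its sum over $i\le N$ is $I(Z;X_1,\dots,X_N)\le\log K$. The last term is $\mathbb E\,d_{KL}(\theta_Z\|\bar\theta(X_{<N}))$, which is therefore at most $\log K/N$. The inequalities of Pinsker and Jensen give the first bound.

For the second, put $P_k=\theta_k^{\otimes(N-1)}$. The distance from $\bar\theta(x)$ to $\theta_k$ is at most the posterior probability that $Z\ne k$. Hence
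$$r_N(G)\le\sum_{j\ne k}\sum_x\frac{w_jP_j(x)\,w_kP_k(x)}{w_jP_j(x)+w_kP_k(x)}\le\sum_{j\ne k}\sqrt{w_jw_k}\Big(\sum_v\sqrt{\theta_{jv}\theta_{kv}}\Big)^{N-1}.$$
The inner sum is at most $\sqrt{1-\Delta^2}$, and $\sum_{j,k}\sqrt{w_jw_k}\le K$. ∎

**Theorem 3 (Uniform inverse bound).** *Let $\sigma=0$. For all $V$, $N$ and $G,G'\in\mathcal O_K$,*
$$W_1(G,G')\le r_N(G)+r_N(G')+3C^*(N,a)\,d_{TV}(B_N,B_N').$$

*Proof.* Let $\nu$ be the law of $\bar\theta(X_{<N})$ under $A_N$, and define $\nu'$ in the same way from $G'$. Then $W_1(G,\nu)\le r_N(G)$ and $W_1(G',\nu')\le r_N(G')$. Pass from $\nu$ to $\nu'$ in two steps. Changing the map $\bar\theta$ to $\bar\theta'$ costs at most $\|A_N-A_N'\|$, by (1). Changing the law of $X_{<N}$ costs at most $d_{TV}(A_N,A_N')$. Thus $W_1(\nu,\nu')\le3d_{TV}(A_N,A_N')$, and Theorem 1 applies. ∎

Let $\Pi$ be the prior under which $w,\theta_1,\dots,\theta_K$ are independent and uniform on their simplices.

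**Corollary 1.** *Let $\sigma=0$, $m\ge2$, and*
$$\epsilon_{m}=\min_{n\le N}\Big\{\sqrt{\frac{2\log K}{n}}+C(en)^{2a}\sqrt{\frac{KV\log(mNKV)}{m}}\Big\}.$$
*For every $G_0\in\mathcal O_K$, given $m$ documents from $p^{\mathscr L}_{G_0,N}$,*
$$\mathbb E\,\Pi\big(W_1(G,G_0)>\epsilon_m\mid\text{data}\big)\le1/m .$$

The proof is in Appendix C. For fixed accuracy and fixed $a$, the number of documents required is linear in $KV$ up to logarithmic factors. The bound holds for exact-fitted and over-fitted models alike, and the topics may lie on the boundary of the simplex.

## 4. Learning LDA in polynomial time

### 4.1. Learning densities and parameters

**Theorem 4.** *Let $a>0$ and $\sigma\in[0,1)$ be known. Let $\delta\in(0,1)$, and let $M\ge1/\delta$ satisfy (4). There is an algorithm with the following property for every $G\in\mathcal O_K$. It reads $M^C$ documents from $B_N$, runs in time $M^C$, and with probability at least $1-\delta$ returns:*

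*(a) (Density estimation) a sampler, running in time $M^C$, for a distribution $\widehat B_N$ with $d_{TV}(\widehat B_N,B_N)\le\delta$;*

*(b) (Parameter estimation) a mixing measure $\widehat G\in\mathcal O_K$ with*
$$W_1(\widehat G,G)\le15\,r_N(G)+\delta\le 11\sqrt{\frac{\log K}{N}}+\delta .$$

The algorithm alternates Theorem 2 with a subroutine for single-topic documents. The subroutine cannot be given samples from $A_N$, since none are available. It may only ask *queries*: it names a function $f:[V]^N\to[-1,1]$ and receives a number within a stated *tolerance* of $A_Nf$. We prove the following in Appendix B.

**Proposition 1.** *There are an absolute integer $C_0$ and an algorithm with the following property. Let $G\in\mathcal O_K$ and $M\ge\max\{200,K,V,N\}$. Using queries of tolerance $M^{-C_0}$, with probability at least $1-1/M$, the algorithm returns a function $\widetilde A\ge0$ on $[V]^N$ and a sampler for a distribution $\widehat A_N$ such that*
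$$\|\widetilde A-A_N\|\le1/M,\qquad\|\widehat A_N-A_N\|\le1/M .$$
*The algorithm, the sampler, and each evaluation of $\widetilde A$ or of a query function take time at most $M^{C_0}$.*

*Proof of Theorem 4.* Put $n_0=0$ and $n_{i+1}=\min\{2n_i+1,N\}$. In stage $i$, run Proposition 1 at length $n_{i+1}$, with $M^4$ in place of $M$. Answer its at most $M^{4C_0}$ queries by Theorem 2 with $\kappa=4C_0$, using fresh documents and the sampler for $\widehat A_{n_i}$ from the previous stage.

If the earlier stages have succeeded, this stage fails with probability at most $2M^{-4}$. Otherwise it returns a sampler with error at most $M^{-4}$, which is what the next stage needs. This sampler does not call the earlier ones, so the costs of the stages add. There are at most $N\le M$ stages. We end with $\widetilde A$ and $\widehat A_N$, both within $M^{-4}$ of $A_N$.

(a) Draw a partition from (2), and fill each block with an initial segment of an independent draw from $\widehat A_N$. There are at most $N$ blocks, so the total variation error is at most $NM^{-4}\le\delta$.

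(b) Put $\widetilde\theta(x)=\widetilde A(x,\cdot)^\circ$ for $x\in[V]^{N-1}$. Draw $M^9$ documents $\widehat X^i$ from $\widehat A_N$, and let $\widetilde G$ be the empirical measure of the points $\widetilde\theta(\widehat X^i_{<N})$.

Couple each $\widehat X^i$, independently over $i$, with a pair $(Z_i,X^i)$ from the true mixture, so that $\mathbb P(\widehat X^i\ne X^i)\le M^{-4}$. If $G^\dagger$ is the empirical measure of the $\theta_{Z_i}$, then
$$W_1(\widetilde G,G)\le M^{-9}\sum_id_{TV}\big(\widetilde\theta(\widehat X^i_{<N}),\theta_{Z_i}\big)+d_{TV}(G^\dagger,G).$$
By (1), the first term has mean at most $r_N(G)+2M^{-4}$. The second has mean at most $(K/M^9)^{1/2}\le M^{-4}$. Changing one draw changes their sum by at most $2M^{-9}$. The bounded differences inequality gives $W_1(\widetilde G,G)\le r_N(G)+4M^{-4}$ with probability at least $1-e^{-M/2}$.

It remains to reduce $\widetilde G$ to $K$ atoms. Consider the $K$-median problem for $\widetilde G$, with centers chosen among its atoms. Its optimal cost is at most $2W_1(\widetilde G,G)$, as one sees by moving each $\theta_k$ to the nearest atom. Metric $K$-median has a polynomial-time approximation algorithm with factor $20/3<7$ [8]. Run it, move each atom to its nearest center, and call the result $\widehat G$. Then $W_1(\widehat G,G)\le15W_1(\widetilde G,G)\le15r_N(G)+\delta$.

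The total failure probability is at most $2M^{-3}+e^{-M/2}\le\delta$. ∎

**Remark 3.**

(i) Taking $N\asymp\epsilon^{-2}\log K$ gives the bounds stated in the introduction. Longer documents can be truncated. Only an upper bound on the number of topics is needed, and no lower bound on the weights.

(ii) Each true topic $\theta_k$ lies within $W_1(\widehat G,G)/w_k$ of an estimated topic. If the topics are $\Delta$-separated, Lemma 2 shows that $N=O(\Delta^{-2}\log(K/\epsilon))$ words give $W_1(\widehat G,G)\le\epsilon$.

(iii) Suppose $G$ has infinitely many atoms, with mass $\tau$ outside $K$ of them. The corpus can be coupled with one generated by the renormalized restriction to those atoms, except with probability $NM^C\tau$. For Dirichlet stick-breaking weights, $\mathbb E\tau$ decays geometrically in $K$. So the theorem also covers the hierarchical Dirichlet process topic model [27].

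### 4.2. Lower bounds

The next theorem places no restriction on computation. Its proof is in Appendix D.

**Theorem 5.** *Suppose an estimator based on $m$ documents of length $N$ satisfies $W_1(\widehat G,G)\le\epsilon$ with probability at least $2/3$, for every $G\in\mathcal O_K$.*

*(a) (Document length) Let $K\ge2^{10}$, $V\ge2\log_2K$, $\epsilon\le1/100$ and $\lambda:=\log K/(10^6N\epsilon^2)\ge2$. Then, for every $a$ and $\sigma$,*
$$m\ge\tfrac15K^{(\log\lambda)/20}.$$

*(b) (Concentration) Let $\sigma=0$, and let $t$ be an integer with $1\le t<a/3$. Let $K\ge t+3$, $V\ge2$ and $\epsilon\le1/(28t)$. Then $m\ge c(a)\epsilon^{-t}$ for every $N$, where $c(a)>0$ depends only on $a$.*

**Remark 4.**

(i) By (a), if $N\epsilon^2=o(\log K)$, no sample size polynomial in $K$ suffices. By Theorem 4, if $N\epsilon^2\ge C\log K$, polynomial time suffices. By (b), the exponent $O(1+a)$ has the right order.

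(ii) The concentration must be known when $N<2K$. Take $V=2$, $K\ge2$, and identify $\Delta^1$ with $[0,1]$. The mean of a Dirichlet process with concentration $a$ and arcsine base measure has law $\mathrm{Beta}(a+\frac12,a+\frac12)$ [9]. The same law arises from concentration $2a+1$ and base measure $\frac12(\delta_0+\delta_1)$. Replace the arcsine law by its $K$-point Gauss quadrature, which has the same first $2K-1$ moments. The two LDA models then coincide for $N\le2K-1$. Their mixing measures are at distance at least $1/8$, as the test function $x(1-x)$ shows.

## 5. Discussions and future work

For bounded concentration, we have shown that LDA is only polynomially harder than its mixture of products, both statistically and computationally. Structural assumptions on the topics are therefore not needed for polynomial-time learning.

Several questions remain. The first is to design an efficient algorithm with the nearly linear sample size of Corollary 1. The second concerns Theorem 4(a), which gives a sampler but not an efficient way to evaluate the likelihood. Such an evaluator would allow one to select $a$ for density estimation by pairwise tests. Third, Theorem 5(b) concerns parameters only, and we do not know whether density estimation is tractable when $a$ is of order $K$. Finally, the proof of Theorem 2 uses the closed form in Lemma 1, and general normalized random measures will need another idea.

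## 6. Proof of the algorithmic correspondence

*Proof of Theorem 2.* We work modulo terms of degree greater than $\ell$, with the submultiplicative norm $\|f\|=\sum_{j\le\ell}\|[f]_j\|$. Put $h=\sum_{j\le\ell}1/j\le\log(eN)$. Since $s_\ell\ge(1-\sigma)/N^2$, condition (4) gives
$$e^{2ah}\le M,\qquad aN\le M,\qquad 1/s_\ell\le M^2 .$$

For $j\le n$, let $\widehat A_j$ be the law of the first $j$ words under $\widehat A_n$. For $n<j\le\ell$, let $\widehat A_j$ be uniform on $[V]^j$. Define $\widehat B^*_j$, $\widehat S$ and $\widehat L$ as in Section 2.1, filling the blocks from the $\widehat A_j$. We can sample from each $\widehat B_j^*$, and Lemma 1 applies to these series.

**Step 1: An exact correction formula.** Put
$$D=F\exp(-a\widehat L)-1=\exp\{a(L-\widehat L)\}-1 .$$
Let $g(y)=\{1-(1+y)^{-\sigma/a}\}/\sigma$ if $\sigma>0$, and $g(y)=a^{-1}\log(1+y)$ if $\sigma=0$. For $\sigma>0$, Lemma 1 gives $1-\sigma S=(1-\sigma\widehat S)(1+D)^{-\sigma/a}$. For $\sigma=0$ it gives $S-\widehat S=a^{-1}\log(1+D)$. In both cases,
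$$S=\widehat S+(1-\sigma\widehat S)\,g(D). \tag{5}$$
The Taylor coefficients of $g(y)=\sum_{r\ge1}g_ry^r$ satisfy
$$|g_r|=\frac{(1+\sigma/a)^{[r-1]}}{a\,r!}\le\frac{(1+\sigma/a)^{r-1}}{a\,r}\le\frac{M^r}{r}.$$
Also $\|1-\sigma\widehat S\|\le2$, because $\sigma\sum_js_jz^j=1-(1-z)^\sigma$.

**Step 2: A constant number of terms suffices.** Write $D=D'+D''$, where $D'$ collects the terms of degree at most $n$. A partition of $[j]$ has at most $j$ blocks, so $\|B_j^*-\widehat B_j^*\|\le jM^{-4}$ for $j\le n$. The part of $a(L-\widehat L)$ of degree at most $n$ therefore has norm at most $aNM^{-4}\le M^{-3}$. Since $\|L\|=\|\widehat L\|=h$, we get
$$\|D'\|\le2M^{-3},\qquad\|D''\|\le e^{2ah}\le M .$$
The part $D''$ need not be small. However, $(D'')^2=0$, because all its terms have degree at least $2n+2>\ell$. Hence
$$\|D^r\|\le\|D'\|^r+r\|D'\|^{r-1}\|D''\|\le2rM(2M^{-3})^{r-1}.$$
Let $T=\kappa+6$ and $g_{\le T}(y)=\sum_{r\le T}g_ry^r$. Then
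$$\|g(D)-g_{\le T}(D)\|\le2M^2\sum_{r>T}(2M^{-2})^{r-1}\le4M^{2-T}.$$
Define
$$A^\sharp=s_\ell^{-1}\big[\widehat S+(1-\sigma\widehat S)\,g_{\le T}(D)\big]_\ell .$$
Since $[S]_\ell=s_\ell A_\ell$, formula (5) yields
$$\|A^\sharp-A_\ell\|\le8M^{4-T}\le\tfrac12M^{-\kappa}. \tag{6}$$

**Step 3: Simulation with signed weights.** Say that a series *has cost $\omega$* if we can generate a number $\xi$ with $|\xi|\le\omega$ and a multiset of words $X$ such that the series equals $\mathbb E[\xi\prod_{v\in X}t_v]$. Costs multiply under products: use independent draws and concatenate. Costs add under sums: choose a summand with probability proportional to its cost and rescale $\xi$.

The series $F$ has cost $\sum_{j=0}^\ell c_j=\prod_{j=1}^\ell(1+a/j)\le e^{ah}$. To simulate it, choose $j$ with probability proportional to $c_j$ and take the first $j$ words of a new document from the corpus.

The series $\exp(-a\widehat L)$ has cost $e^{ah}$. Draw independent $R_j\sim\mathrm{Poisson}(a/j)$ for $j\le\ell$. Concatenate $R_j$ independent documents from $\widehat B_j^*$ for each $j$, and put $\xi=e^{ah}(-1)^{\sum_jR_j}$. This is correct because $\mathbb E(-\widehat B_j^*)^{R_j}=e^{-a/j}\exp(-a\widehat B_j^*/j)$. If $\sum_jjR_j>\ell$, we may return $\xi=0$ without generating any words.

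Thus $D$ has cost at most $M+1$. The series $\widehat S$ and $1-\sigma\widehat S$ have costs at most $h$ and $2$. To extract the part of degree $\ell$, set $\xi=0$ unless $X$ has $\ell$ words. It follows that $A^\sharp$ has cost $M^{O(T)}$. One draw uses at most $T$ documents from the corpus, and $TM^{O(1)}$ operations and calls to the sampler.

**Step 4: Averaging.** Generate $(\xi,X)$ for $A^\sharp$, put the words of $X$ in uniformly random order, and record $\xi f(X)$, or zero if $\xi=0$. The expectation is the value at $A^\sharp$ of a linear functional of norm at most one. Since $A_\ell$ is exchangeable, the same functional takes the value $A_\ell f$ at $A_\ell$. By (6), the bias is at most $\frac12M^{-\kappa}$. By Hoeffding's inequality, an average of $M^{O(\kappa)}$ independent records is within $\frac12M^{-\kappa}$ of its mean with probability at least $1-M^{-2\kappa}$. ∎

## Appendix

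**Outline of the appendix.** Appendix A shows that the constant in Theorem 1 is sharp. Appendix B proves Proposition 1. Appendix C proves Corollary 1, and Appendix D proves Theorem 5.

### A. Proof of Theorem 1 (sharpness)

Take a vocabulary of $J+2$ words, $J\ge a$, with variables $t_1,\dots,t_J,y,y'$. Let $G_0$ be uniform on the $J$ topics that are point masses at the first $J$ words. By Lemma 1, its series is $F_0=\prod_j(1-t_j)^{-a/J}$. Put
$$E=(1-y)^{-a}-(1-y')^{-a},\qquad\Omega=\frac{E}{aF_0},\qquad\omega_n=n[\Omega]_n .$$

We first show that $\Omega$ is an admissible perturbation of $L$. Let $\partial$ be the sum of the partial derivatives in all $J+2$ variables. Both $F_0$ and $E$ satisfy $(\partial-\mathsf D)f=af$. Since $\partial-\mathsf D$ is a derivation, $\partial\Omega=\mathsf D\Omega$. That is, $\partial\omega_n=n\omega_{n-1}$, with $\omega_0=0$.

The polynomials $\theta^{\otimes N}$, with $\theta$ in the simplex, span the homogeneous polynomials of degree $N$. So $\omega_N=\int\theta^{\otimes N}d\nu(\theta)$ for some finitely supported signed measure $\nu$. Applying $\partial$ repeatedly gives $\omega_n=\int\theta^{\otimes n}d\nu$ for $0\le n\le N$. The case $n=0$ shows that the positive and negative parts $\nu_\pm$ have the same mass $\beta$.

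For small $u>0$, let $G_\pm=(1-u\beta)G_0+u\nu_\pm$. Then $A_n^+-A_n^-=u\omega_n$. Up to degree $N$ we thus have $L^+-L^-=u\Omega$ and
$$F^+-F^-=uaF_0\Omega+O(u^2)=uE+O(u^2).$$
Therefore $\|B_N^+-B_N^-\|=2u+O(u^2)$. As $u\to0$, the ratio of the two distances in Theorem 1 tends to
$$\frac{\|\omega_N\|}2=\frac Na\sum_{j=1}^Nc_j\,\big\|[1/F_0]_{N-j}\big\|,$$
where we used that $E$ and $F_0$ involve different variables.

The norms $\|[1/F_0]_n\|$ have generating function $\{2-(1-z)^{a/J}\}^J$. This tends to $(1-z)^{-a}$ coefficientwise as $J\to\infty$. So the ratio approaches
$$\frac Na\sum_{j=1}^Nc_jc_{N-j}=\frac Na\cdot\frac{(2a)^{[N]}-a^{[N]}}{N!}=C^*(N,a).\qquad∎$$

### B. Proof of Proposition 1

#### B.1. Setup

A quantity is *polynomial* if it is at most an absolute power of $M$. Put
$$\varepsilon=M^{-8},\qquad H=M^{10},\qquad J=M^7,\qquad\rho(\theta,\mu)=\sum_v\frac{\theta_v^3}{\mu_v^2}\ \ge1 .$$
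Further parameters are fixed in the following order.

1. The parameters $\eta,b,b',\lambda,\beta$ of Steps 1 and 2, which depend only on $M$.
2. The weight threshold $w_*=\varepsilon/\{K(1+\beta^4)\}$. Call $k$ *heavy* if $w_k\ge w_*$.
3. An accuracy $\tau$, so small that $\zeta=(2\tau/w_*)^{1/2}$ meets the requirements below.

All of them, and their reciprocals, are polynomial. Each Monte Carlo step uses polynomially many fresh draws, enough to make its failure probability at most $M^{-3}$.

A list $\mathcal L$ of at most $J$ strictly positive distributions on $[V]$ is *good for $n$* if every heavy $k$ has some $\mu\in\mathcal L$ with $\rho(\theta_k,\mu)^n\le H$. The uniform distribution alone is good for $n=1$. We will turn a list that is good for $n\le N/2$ into one that is good for $2n$. Write $P_k=\theta_k^{\otimes n}$.

**Lemma 3.** *Let $2j\le N$, and let $Z:[V]^j\to\mathbb R^d$, with $d$ and $\sup|Z|$ polynomial. Polynomially many queries of inverse polynomial tolerance yield a matrix $U$ with $\min\{K,d\}$ orthonormal columns such that $|(I-UU^\top)\theta_k^{\otimes j}Z|\le\zeta$ for all heavy $k$.*

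*Proof.* We may assume $d>K$. Put $m_k=\theta_k^{\otimes j}Z$. If $x$ and $x'$ are disjoint strings of $j$ words in a document from $A_N$, then
$$\Sigma=\mathbb E\,Z(x)Z(x')^\top=\sum_kw_km_km_k^\top$$
has rank at most $K$. Query its entries to obtain a symmetric $\widehat\Sigma$ within $\tau$ in operator norm. Let $U$ hold the top $K$ eigenvectors of $\widehat\Sigma$. A unit vector $u$ orthogonal to them satisfies
$$w_k(u^\top m_k)^2\le u^\top\Sigma u\le\lambda_{K+1}(\widehat\Sigma)+\tau\le2\tau,$$
by Weyl's inequality. ∎

#### B.2. Doubling the length

Let $\mathcal L$ be good for $n\le N/2$.

**Step 1: A subspace for each member of the list.** Fix $\mu\in\mathcal L$. We build maps $\Phi_j$ on $[V]^j$ with at most $K$ coordinates, orthonormal in $L^2(\mu^{\otimes j})$, starting from $\Phi_0=1$. Given $\Phi_{j-1}$, put
$$\Psi(x,v)=\Phi_{j-1}(x)\otimes e_v/\sqrt{\mu_v},$$
where $e_v$ is the $v$th unit vector of $\mathbb R^V$. This map has at most $KV$ orthonormal coordinates. Apply Lemma 3 to $\Psi1\{|\Psi|\le b\}$, and set $\Phi_j=U^\top\Psi$. Evaluating $\Phi_j$ takes $j$ matrix products.

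Let $k$ be heavy with $\rho(\theta_k,\mu)^n\le H$, and abbreviate $\rho=\rho(\theta_k,\mu)$. Put $f_j=(\theta_k/\mu)^{\otimes j}$. With norms taken under $\mu^{\otimes j}$, we have $\|f_j\|_2\le\|f_j\|_3=\rho^{j/3}\le H^{1/3}$. Let $d_j$ be the $L^2$ distance from $f_j$ to the span of $\Phi_j$.

The distance from $f_j$ to the span of $\Psi$ is $d_{j-1}\|f_1\|_2$. Its projection on that span has coefficient vector $\theta_k^{\otimes j}\Psi$. By the inequalities of Bessel, Hölder and Markov, truncating $\Psi$ changes this vector by at most
$$\|f_j1\{|\Psi|>b\}\|_2\le H^{1/3}(KV/b^2)^{1/6}.$$
Hence $d_j\le\rho^{1/3}d_{j-1}+H^{1/3}(KV/b^2)^{1/6}+\zeta$, and
$$d_n\le nH^{1/3}\big\{H^{1/3}(KV/b^2)^{1/6}+\zeta\big\}\le\eta:=\frac{\varepsilon}{8\sqrt J},$$
for $b$ large and $\zeta$ small. Write $\Phi_\mu$ for the final map $\Phi_n$.

**Step 2: Bounded features that reproduce the heavy components.** Let $R$ be the average of $\mu^{\otimes n}$ over $\mathcal L$. Let $\Xi$ be the concatenation of the maps $\Phi_\mu\,\mu^{\otimes n}/R$, and put $u_k=P_k/R$. Since $\mu^{\otimes n}\le JR$, we have $R|\Xi|^2\le KJ^2$. For each heavy $k$, Step 1 gives a vector $\gamma_k$ with $|\gamma_k|\le H^{1/3}$ such that, with norms now taken under $R$,
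$$\|u_k-\gamma_k^\top\Xi\|_2\le\sqrt J\eta,\qquad\|u_k\|_3^3\le J^2H .$$
Put $\bar\Xi=\Xi1\{|\Xi|\le b'\}$. For $b'$ large,
$$\|u_k-\gamma_k^\top\bar\Xi\|_2\le\sqrt J\eta+(J^2H)^{1/3}(KJ^2/b'^2)^{1/6}\le\varepsilon/4 .$$

Let $\Gamma=R(\bar\Xi\bar\Xi^\top)$, and consider the ridge regression operator $\mathsf Tu=\bar\Xi^\top(\Gamma+\lambda I)^{-1}R(\bar\Xi u)$ on $L^2(R)$. Diagonalizing $\Gamma$ shows that $0\preceq\mathsf T\preceq I$ and $\|(I-\mathsf T)\gamma^\top\bar\Xi\|_2\le\sqrt\lambda|\gamma|$. Thus $\|u_k-\mathsf Tu_k\|_2\le\varepsilon/2$ for $\lambda$ small.

Replace $\Gamma$ by an average $\widehat\Gamma\succeq0$ over draws from $R$. This changes $\mathsf Tu_k$ pointwise by at most $b'^2\lambda^{-2}\|\widehat\Gamma-\Gamma\|_{\rm op}$, which we make at most $\varepsilon/2$. Define
$$Z=(\widehat\Gamma+\lambda I)^{-1/2}\bar\Xi,\qquad m_k=P_kZ,\qquad\beta=b'/\sqrt\lambda\ \ge 1 .$$
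Then $|Z|\le\beta$, $|m_k|\le\beta$ for every $k$, and
$$\|P_k-(m_k^\top Z)R\|\le\varepsilon\quad\text{for every heavy }k. \tag{7}$$
Note that $\beta$ does not depend on $w_*$.

**Step 3: A distribution that nearly dominates the heavy components.** Apply Lemma 3 to $Z$. Put $Z'=U^\top Z\in\mathbb R^r$, where $r\le K$, and $y_k=U^\top m_k$. If $\beta\zeta\le\varepsilon$, then (7) gives $\|P_k-(y_k^\top Z')R\|\le2\varepsilon$ for heavy $k$.

Let $\widehat R$ be the empirical measure of polynomially many draws from $R$. By Hoeffding's inequality and a net, $\widehat R|y^\top Z'|$ is within $1/2$ of $R|y^\top Z'|$ for all $y\in[-\beta,\beta]^r$. Define
$$\mathcal C=\{y\in[-\beta,\beta]^r:\widehat R|y^\top Z'|\le2\},\qquad q(x)=1+\max_{y\in\mathcal C}y^\top Z'(x).$$
The function $q$ is computed by a linear program, and $1\le q\le1+K\beta^2$. For heavy $k$ we have $y_k\in\mathcal C$, so $\|(P_k-qR)_+\|\le2\varepsilon$.

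Choose $y^1,\dots,y^r\in\mathcal C$ to maximize the absolute value of their determinant. By Cramer's rule, every $y\in\mathcal C$ is a combination of them with coefficients in $[-1,1]$. So the total mass of $qR$ is at most $1+\sum_iR|(y^i)^\top Z'|\le4K$. The distribution $Q^*=(qR)^\circ$ therefore satisfies $\|(P_k-4KQ^*)_+\|\le2\varepsilon$.

We next approximate the conditional distributions of $Q^*$. The marginal of $qR$ on the first $i$ words is
$$g_i(x)=|\mathcal L|^{-1}\sum_{\mu\in\mathcal L}\mu^{\otimes i}(x)\,\mathbb E_{x'\sim\mu^{\otimes(n-i)}}\,q(x,x').$$
Define $\widehat g_i$ by replacing each expectation with an average over $s$ draws, the same draws for all $x$. Then $\mathbb E\|\widehat g_i-g_i\|\le\sup q/\sqrt s$.

Let $\widehat Q$ be the distribution whose $i$th conditional is $\widehat g_i(x_{<i},\cdot)^\circ$. Replacing the conditionals one at a time and using (1) gives $\|\widehat Q-Q^*\|\le2\sum_i\|\widehat g_i-g_i\|$. By Markov's inequality, a polynomial $s$ makes this at most $\varepsilon/(4K)$.

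Finally, define $Q$ by
$$Q(v\mid x_{<i})=\Big(1-\frac1{2n}\Big)\widehat Q(v\mid x_{<i})+\frac1{2nV}.$$
Then $Q\ge\widehat Q/2$, so
$$\|(P_k-8KQ)_+\|\le3\varepsilon\quad\text{for every heavy }k. \tag{8}$$

**Step 4: The new list.** Draw $M^6$ documents from $Q$. The new list consists of the at most $J$ conditionals $\mu_i=Q(\cdot\mid x_{<i})$ met along them.

Fix a heavy $k$. Along a document, put $\rho_i=\rho(\theta_k,\mu_i)$ and $\Lambda_i=\prod_{j\le i}\theta_k(x_j)/\mu_j(x_j)$. Under $Q$, the process $\Lambda_i^3/\prod_{j\le i}\rho_j$ is a martingale of mean one.

Let $T$ be the first $i$ with $\Lambda_i>16K$, and let $\mathcal E=\{T\le n\}$. Then $P_k(\mathcal E)=\mathbb E_Q[\Lambda_T;\mathcal E]\ge16KQ(\mathcal E)$. By (8), also $P_k(\mathcal E)\le8KQ(\mathcal E)+3\varepsilon$. Hence $P_k(\mathcal E)\le6\varepsilon$. Since $\mu_i\ge1/(2nV)$, we have $\Lambda_T\le32KnV$ on $\mathcal E$, and so
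$$\mathbb E_Q[\Lambda_T^3;\mathcal E]\le(32KnV)^2\cdot6\varepsilon\le\tfrac12 .$$
Optional stopping at $\min\{T,n\}$, together with $\rho_j\ge1$, gives
$$1\le\tfrac12+(16K)^3\,\mathbb E_Q\prod_{i\le n}\rho_i^{-1}.$$
The product thus lies in $[0,1]$ and has mean at least $2M^{-5}$. So it is at least $M^{-5}$ with probability at least $M^{-5}$. In that case $\min_i\rho_i^{2n}\le M^{10}=H$.

The probability that all $M^6$ documents fail for some heavy $k$ is at most $Ke^{-M}\le M^{-3}$. Otherwise the new list is good for $2n$, and hence for every smaller length. The constants $H$ and $J$ have not changed.

#### B.3. Conclusion

Double the length until the list is good for $n=\lfloor N/2\rfloor$, and perform Steps 1 and 2 at this length. If $N=1$, take $n=0$ and $R=Z=1$. There are at most $4M$ Monte Carlo steps, so the total failure probability is at most $1/M$.

Write a document as $(x,v,x')$, where $x,x'\in[V]^n$ and $v$ is one word or is empty. In the latter case put $\theta_k(v)=1$. The matrices $\Sigma_v=\sum_kw_k\theta_k(v)m_km_k^\top$ can be estimated by queries, as in Lemma 3. The function
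$$R(x)R(x')\,Z(x)^\top\Sigma_vZ(x')$$
is obtained from $A_N$ by replacing each $P_k$ with $(m_k^\top Z)R$. By (7), the heavy components contribute an $\ell_1$ error of at most $3\varepsilon$. The others contribute at most $Kw_*(1+\beta^4)=\varepsilon$.

Use estimates of the $\Sigma_v$ with operator norm error at most $\varepsilon/(V\beta^2)$, and let $\widetilde A$ be the positive part of the resulting function. Then $\|\widetilde A-A_N\|\le5\varepsilon$.

Moreover, $\widetilde A$ is at most $2V\beta^4$ times the distribution that draws $x,x'$ from $R$ and $v$ uniformly. Rejection sampling, stopped after polynomially many trials, therefore produces a distribution $\widehat A_N$ within $\varepsilon$ of $\widetilde A^\circ$. By (1), $\|\widehat A_N-A_N\|\le11\varepsilon\le1/M$. ∎

### C. Proof of Corollary 1

We use the bracketing argument of [28], keeping track of $K$ and $V$. Write $G_0$ with $K$ atoms, allowing zero weights. Put $u=1/(m^2N)$ and $B^0=p^{\mathscr L}_{G_0,N}$. Let $\mathrm{LR}(G)$ be the likelihood ratio of the corpus under $G$ against $G_0$. By (2), each $B_N(x)$ is a polynomial of degree at most $2N$ in $(w,\theta)$, with non-negative coefficients.

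The event that $w\ge(1-u)w^0$ and $\theta_k\ge(1-u)\theta_k^0$ coordinatewise, for all $k$, has prior probability $u^{KV-1}$. On it, $\mathrm{LR}\ge(1-u)^{2Nm}\ge e^{-2}$. So for any set $\mathcal G$,
$$\Pi(\mathcal G\mid\text{data})\le e^2u^{-KV}\sup_{\mathcal G}\mathrm{LR}. \tag{9}$$

Let $\mathcal G$ be the set where $\sum_x\sqrt{B_N(x)B^0(x)}\le1-\epsilon^2$. Round the coordinates of $w$ up to positive multiples of $u/K$, and those of the topics up to positive multiples of $u/V$. There are at most $(KV/u)^{2KV}$ outcomes. Each gives a function $\bar B\ge B_N$ of total mass at most $(1+u)^{2N}\le1+4/m^2$. If $\bar B$ arises from a member of $\mathcal G$, the Cauchy–Schwarz inequality gives $\sum_x\sqrt{\bar B(x)B^0(x)}\le1-\epsilon^2+2/m$. Hence
$$\mathbb E\sup_{\mathcal G}\mathrm{LR}^{1/2}\le(KV/u)^{2KV}e^{2-m\epsilon^2}.$$

A probability is at most its square root, so (9) yields $\mathbb E\,\Pi(\mathcal G\mid\text{data})\le e^3(KV/u)^{3KV}e^{-m\epsilon^2}$. This is at most $1/m$ when $m\epsilon^2=CKV\log(mNKV)$. Outside $\mathcal G$ we have $d_{TV}(B_N,B^0)\le\sqrt2\epsilon$, and the same bound holds for the marginals of any length $n\le N$. Apply Theorem 3 and Lemma 2 at length $n$. ∎

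### D. Proof of Theorem 5

In each part we find $G,G'\in\mathcal O_K$ with $W_1(G,G')>2\epsilon$. The estimator then distinguishes them with probability at least $2/3$, which forces $m\,d_{TV}(B_N,B_N')\ge1/3$.

**Proof of part (a).** Put $d=\lfloor\log_2K\rfloor\ge10$, $t=\lfloor d/10\rfloor$ and $h=100\epsilon$. Use the $2d$ words $(i,\xi)\in[d]\times\{\pm1\}$. For $s\in\{\pm1\}^d$, let
$$\theta_s(i,\xi)=\frac{1+h\xi s_i}{2d}.$$
Then $d_{TV}(\theta_s,\theta_{s'})$ is $h/d$ times the Hamming distance between $s$ and $s'$.

Let $G$ be the law of $\theta_s$ for uniform $s$. By Carathéodory's theorem, some law on the cube has the same moments up to degree $t$ as the uniform law, and has at most $\sum_{j\le t}\binom dj\le e^{d/3}$ atoms. Let $G'$ be the corresponding mixing measure.

By Hoeffding's inequality, a uniform $s$ lies within Hamming distance $d/20$ of one of these atoms with probability at most $e^{d/3-0.405d}\le1/2$. Hence $W_1(G,G')\ge h/40>2\epsilon$.

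Let $s^{(j)}$ index the topic of the $j$th word $(i_j,\xi_j)$. The density of $B_N$ with respect to the uniform distribution is
$$\sum_{I\subset[N]}h^{|I|}\Big(\prod_{j\in I}\xi_j\Big)\,\mathbb E\prod_{j\in I}s^{(j)}_{i_j}.$$
Terms with different $I$ are orthogonal, and the term indexed by $I$ is determined by $B_{|I|}$. For $j\le t$ we have $A_j=A_j'$, and therefore $B_j=B_j'$. Thus only terms with $|I|>t$ differ between the two models, each by at most $2h^{|I|}$. Since $t+1\ge(\log K)/10$,
$$d_{TV}(B_N,B_N')^2\le\sum_{j>t}\binom Njh^{2j}\le\sum_{j>t}\Big(\frac{eNh^2}{j}\Big)^j\le\sum_{j>t}\lambda^{-j}\le2K^{-(\log\lambda)/10}.$$
This proves (a).

**Proof of part (b).** Use two words, and identify a topic with a point of $[0,1]$. Let $\nu_0$ and $\nu_1$ give mass $2^{1-t}\binom tj$ to the point $j/t$, for even and odd $j$ respectively. Their moments of order less than $t$ agree.

Put $h=7t\epsilon\le1/4$. Let $G_i$ give mass $1/3$ to each of $0$ and $1$, and spread the remaining third as the law of $\frac12+h\xi$ with $\xi\sim\nu_i$. Then $G_i\in\mathcal O_K$ and $W_1(G_0,G_1)\ge h/(3t)>2\epsilon$.

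By the aggregation property of the Dirichlet distribution, the word probability of a document under $G_i$ is
$$\omega\beta+(1-\omega)\big(\tfrac12+h\bar\xi_i\big).$$
Here $\omega\sim\mathrm{Beta}(2a/3,a/3)$, $\beta\sim\mathrm{Beta}(a/3,a/3)$ and $\bar\xi_i\in[0,1]$ are independent, and $\bar\xi_i$ is the mean of a Dirichlet process with parameter $(a/3)\nu_i$. By (2), the moments of $\bar\xi_0$ and $\bar\xi_1$ of order less than $t$ agree.

Since $a/3>t$, the density $f$ of $\beta$ has $t$ integrable weak derivatives on $\mathbb R$. Given $\omega$, we are comparing the laws of $\beta+h\bar\xi_i(1-\omega)/\omega$ for $i=0,1$. Taylor's formula in $L^1$ shows that their total variation distance is at most $\|f^{(t)}\|_{L^1}(h/\omega)^t$. Also $\mathbb E\omega^{-t}<\infty$, because $2a/3>t$.

So the two laws of the word probability are within $C(a)\epsilon^t$ in total variation, where $C(a)$ depends only on $a$. The same then holds for the laws of documents of any length. ∎
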